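\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
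\newcommand{\Irr}{\mathrm{Irr}\,}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ind}{\mathrm{ind}}

\title[Quantum symmetries of strongly self-absorbing $C^*$-algebras]
{A local--global principle for finite depth inclusions and quantum symmetries of strongly self-absorbing $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be a unitary fusion category and let $\cZ$ be the Jiang--Su algebra. For a prime $p$, let $\cD_{(p)}$ be the UHF algebra whose $K_0$-group is $\Z$ localized at $p$. We prove:
\begin{enumerate}
\item $\cC$ acts on $\cZ$ if and only if it acts on $\cD_{(p)}$ for every $p$. In that case it acts outerly on $\cZ$.
\item An irreducible standard invariant of finite depth comes from an inclusion $\cZ\subset\cZ$ if and only if it comes from an inclusion $\cD_{(p)}\subset\cD_{(p)}$ for every $p$.
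\end{enumerate}
Combining this with modular representation theory, we obtain the following applications.
\begin{enumerate}
\item[(3)] There are unitary fusion categories which act outerly on $\cZ$ and have no fiber functor.
\item[(4)] If $H$ is a cyclic Sylow $p$-subgroup of a finite group $G$, then the group-theoretical category $\cC(G,H)$ acts on $\cZ$ if and only if the projective cover of the trivial $\F_pG$-module has dimension $|H|$.
\item[(5)] The Watatani indices of irreducible finite depth inclusions $\cZ\subset\cZ$ are exactly the positive integers other than $2$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

A separable unital C*-algebra $\cD\neq\C$ is strongly self-absorbing when its first factor embedding into $\cD\otimes\cD$ is approximately unitarily equivalent to an isomorphism \cite{TW}. The finite ones which satisfy the Universal Coefficient Theorem (UCT) are indexed by the unital subrings $R\subset\Q$ \cite{TWW}. We write $\cD_R$ for the one with $K_0$-group $R$. Thus $\cD_\Z$ is the Jiang--Su algebra $\cZ$ \cite{JS}, the others are the UHF algebras of infinite type, and $\cD_\Q$ is the universal UHF algebra $\cU_\infty$. We abbreviate $\cD_{\Z_{(p)}}$ to $\cD_{(p)}$. Every strongly self-absorbing algebra absorbs $\cZ$ \cite{Wi1}, and so does every algebra covered by the classification theorem for simple nuclear C*-algebras. A symmetry of $\cZ$ is therefore a symmetry of all these algebras.

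Osaka and Teruya \cite{OT} studied inclusions $P\subset A$ of finite Watatani index \cite{Wa} in which $A$ is strongly self-absorbing. They used a Rokhlin property to conclude, in several cases, that $P\cong A$. That property requires projections, so it never holds for a proper subalgebra of $\cZ$. One is led to ask which inclusions $\cD\subset\cD$ exist at all. For inclusions of finite depth \cite{Iz}, this is a question about actions of fusion categories.

C.~Jones \cite{Jo} and Evington and Gir\'on Pacheco \cite{EG} showed that such actions can be obstructed. A fusion category which acts on some $\cD_R$ has integer dimensions, and the twisted category $\Hilb_G^\omega$ of a finite group acts on $\cZ$ only if $\omega$ is a coboundary \cite{EG}. In the positive direction, a unitary fiber functor is an action on $\C$, and hence gives an action on $\cZ$. There are also inductive limit actions on AF algebras \cite{CHJ}. Kitamura \cite{Ki1} realized every countable module over a fusion ring by an action on a Kirchberg algebra, provided that a certain integer acts invertibly on the module. He also used the representation category of $\mathrm{SU}_q(2)$, which has infinitely many simple objects, to embed each unital Kirchberg algebra irreducibly in itself with any index at least $4$. See \cite{Ki2} for further quantum symmetries of classifiable algebras, and \cite{STW} for a survey of problems. Two basic questions are whether a fusion category without a fiber functor can act on $\cZ$, and whether $\cZ$ contains a proper copy of itself with finite depth.

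In this paper we answer both questions affirmatively. The main result is a local--global principle (Theorem~\ref{thm:main}). It says that the existence of an action on $\cD_R$ can be decided one prime at a time, with no compatibility between the actions at different primes. In particular, for each integral fusion category there is a smallest ring $R$ such that the category acts on $\cD_R$.

Section 2 sets up an averaging construction, which turns ordinary homomorphisms and homotopies into equivariant ones. It is the regular half-braiding of Neshveyev and Yamashita \cite{NY} with a correspondence inserted. Section 3 gives a criterion for a category to act on $\cD_{(p)}$. In Section 4 we prove the main theorem. The strategy comes from the description of $\cZ$ by R\o rdam and Winter \cite{RW} and from Winter's localization technique \cite{Wi2}. We use the classification of C*-algebras and their embeddings, but no equivariant classification theorem. In Section 5 we decide the local problem for the categories $\Hilb_G^\omega$, and for the categories $\cC(G,H)$ with $H$ a cyclic Sylow subgroup. The groups $\PSL_2(\F_p)$ with $p\geq13$ give actions on $\cZ$ of categories without fiber functors. The last section determines the indices of irreducible finite depth inclusions $\cD_R\subset\cD_R$. We do not solve the local problem for an arbitrary fusion category.

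\section{Actions and averaging}

Throughout, $\cC$ is a strict unitary multifusion category with unit $\bigoplus_{i\in I}\one_i$, such that every $\cC_{ij}=\one_i\otimes\cC\otimes\one_j$ is nonzero. The set $I$ has one element for a fusion category and two for an inclusion. We fix $o\in I$, consider only objects lying in some $\cC_{ij}$, and write $XY$ for $X\otimes Y$. Standard solutions of the conjugate equations are denoted by
\[
\gamma_X\colon\one_j\to\bar XX,\qquad \bar\gamma_X\colon\one_i\to X\bar X,\qquad \|\gamma_X\|^2=\|\bar\gamma_X\|^2=d(X).
\]
The number $\Delta=\sum_{X\in\Irr\cC_{ij}}d(X)^2$ does not depend on $i$ and $j$. We refer to \cite{EGNO} for tensor categories.

A \emph{correspondence} is a finitely generated projective right Hilbert module with a unital left action by adjointable operators.

\begin{dfn}\label{def:action}
An \emph{action} $\bA$ of $\cC$ consists of nonzero unital C*-algebras $A_i$ and a unitary tensor functor which sends $X\in\cC_{ij}$ to an $A_i$-$A_j$ correspondence $A_X$, with $A_{\one_i}=A_i$. We write $A_t$ for the image of a morphism $t$, and we write the unitaries $A_X\otimes_{A_j}A_Y\to A_{XY}$ as products. The action is \emph{outer} if the functor is fully faithful.

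A \emph{morphism} $\ph\colon\bA\to\bB$ is a natural family of linear maps $A_X\to B_X$ which preserves products, inner products and units.
\end{dfn}

We recall some consequences of the conjugate equations (see \cite{KPW}). Finite generation of $A_X$ is automatic. For a morphism $\ph$, the set $\ph(A_X)$ generates $B_X$ as a right module, so $\ph_*[A_X]=[B_X]$ in $K_0(B_j)$. If $X\neq0$, then $A_X$ is full and its left action is faithful. If every $A_i$ has trivial center, then by Frobenius reciprocity $\bA$ is outer exactly when $A_X$ has no nonzero $A_i$-central vector for any $X\in\Irr\cC_{ii}\setminus\{\one_i\}$ and any $i$.

We can form inductive limits of actions along injective morphisms. For a unital C*-algebra $D$ we have the action $\bA\otimes D$, with correspondences $A_X\otimes D$. If $D$ is simple and $\bA$ is outer, then $\bA\otimes D$ is outer, as one sees by slicing a central vector with functionals on $D$.

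\begin{dfn}
An \emph{equivariant correspondence} $E$ from $\bA$ to $\bB$ is a family of $A_i$-$B_i$ correspondences $E_i$ with unitary bimodule maps
\[
v_X\colon A_X\otimes E_j\to E_i\otimes B_X\qquad(X\in\cC_{ij})
\]
which are natural in $X$ and compatible with products.
\end{dfn}

Equivariant correspondences can be added and composed. Any family of full, finitely generated projective Hilbert $B_i$-modules $E_i$ gives an action $\bB^E$ on the algebras $\End(E_i)$, with
\[
B^E_X=\Hom_{B_j}(E_j,E_i\otimes B_X).
\]
If $E$ is an equivariant correspondence from $\bA$, then $\xi\mapsto v_X(\xi\otimes\,\cdot\,)$ is a morphism $\bA\to\bB^E$, which we call the \emph{associated morphism}. If $W$ is a full equivariant correspondence from $\bB$ to $\bM$, then $T\mapsto T\otimes1_W$ gives a morphism $\bB^E\to\bM^{E\otimes W}$. The composite of these two morphisms is the one associated with $E\otimes W$.

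\begin{dfn}\label{def:model}
A \emph{rank function} $r$ assigns a positive integer to each nonzero object, in such a way that $r(X\oplus X')=r(X)+r(X')$, and $r(XY)=r(X)r(Y)$ for $X\in\cC_{ij}$ and $Y\in\cC_{jk}$.

Let $R\subset\Q$ be a unital subring. An \emph{$R$-model} of $(\cC,r)$ is an action $\bA$ such that
\begin{enumerate}
\item each $A_i$ is separable and nuclear, satisfies the UCT, and has a faithful tracial state;
\item $(K_0(A_i),[1],K_1(A_i))\cong(R,1,0)$;
\item $[A_X]=r(X)[1]$ in $K_0(A_j)$ for $X\in\cC_{ij}$.
\end{enumerate}
We say that $(\cC,r)$ \emph{acts on} $\cD_R$ if it has an $R$-model with $A_i\cong\cD_R$ for all $i$.
\end{dfn}

In a model, we call the class of a module in $K_0(A_i)=R$ its \emph{rank}. The dimension is the only positive character of a fusion ring, so $r=d$ on each $\cC_{ii}$. Hence $r(X)r(\bar X)=d(X)^2$, and $\Delta$ is an integer.

If a fusion category acts on $\cD_R$ in the sense of Definition~\ref{def:action}, then $X\mapsto[A_X]$ is a positive character with rational values. So the category is integral, and the action is an $R$-model for $r=d$. Thus the rank function carries information only when $|I|>1$. We fix a rank function $r$ until the end of Section 4.

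\begin{lem}\label{lem:cylinder}
Let $\ph^s\colon\bB^s\to\bM$ $(s=0,1)$ be morphisms. Then
\[
A_X=\{(b_0,f,b_1)\in B^0_X\oplus C([0,1],M_X)\oplus B^1_X : f(s)=\ph^s(b_s)\text{ for }s=0,1\}
\]
defines an action $\bA$, called the \emph{cylinder} of $\ph^0$ and $\ph^1$. If the algebras $B^s_i$ and $M_i$ have trivial $K_1$, there is an exact sequence
\begin{equation}\label{eq:MV}
0\to K_0(A_i)\to K_0(B^0_i)\oplus K_0(B^1_i)\xrightarrow{\ph^0_*-\ph^1_*}K_0(M_i)\to K_1(A_i)\to0.
\end{equation}
If $\bB^s$ is an $R_s$-model, $\bM$ is a $\Q$-model, and $R_0+R_1=\Q$, then $\bA$ is an $(R_0\cap R_1)$-model.
\end{lem}

\begin{proof}
All operations are defined pointwise, and the product $A_X\otimes A_Y\to A_{XY}$ is isometric. The space $A_X$ is a $C([0,1])$-module. It maps onto its fibers, which are $B^s_X$ at the end points and $M_X$ at interior points, and the fiberwise norm of an element is upper semicontinuous. The range of the product is a closed $C([0,1])$-submodule with dense image in every fiber. A partition of unity shows that it is all of $A_{XY}$.

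The algebra $A_i$ is an extension of $B^0_i\oplus B^1_i$ by $C_0((0,1),M_i)$. This gives \eqref{eq:MV}. In the last statement it also gives separability, nuclearity and the UCT. We obtain a faithful trace by combining faithful traces at the end points with the integral of a faithful trace on $M_i$. The maps $\ph^s_*$ are the inclusions $R_s\subset\Q$, so the $K$-groups are as required. The rank of $A_X$ can be computed in $B^0_j$.
\end{proof}

Let $\bA$ and $\bB$ be actions, and let $E$ be any $A_o$-$B_o$ correspondence. Its \emph{average} is the family
\[
\widehat E_i=\bigoplus_{Y\in\Irr\cC_{io}}A_Y\otimes_{A_o}E\otimes_{B_o}B_{\bar Y}.
\]

\begin{lem}\label{lem:average}
The average $\widehat E$ is an equivariant correspondence from $\bA$ to $\bB$. It is additive in $E$, and it is full if $E$ is full. Moreover:
\begin{enumerate}
\item If $W$ is an equivariant correspondence from $\bB$ to $\bM$, then $\widehat E\otimes W$ is isomorphic to the average of $E\otimes W_o$.
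\item If $\bA$ and $\bB$ are models and $E$ has rank $N$, then the summand of $\widehat E_i$ indexed by $Y$ has rank $d(Y)^2N$. So $\widehat E_i$ has rank $\Delta N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X\in\cC_{ij}$, $Y\in\Irr\cC_{jo}$ and $Z\in\Irr\cC_{io}$. For $t\colon Z\to XY$ put
\[
t'=\Big(\frac{d(Y)}{d(Z)}\Big)^{1/2}(1\otimes1\otimes\bar\gamma_Y^*)(1\otimes t\otimes1)(\gamma_Z\otimes1)\colon\bar Y\to\bar ZX.
\]
The map $t\mapsto t'$ is a unitary $\Hom(Z,XY)\to\Hom(\bar Y,\bar ZX)$ for the inner products given by composition. Define the component of $v_X$ from $A_{XY}\otimes E\otimes B_{\bar Y}$ to $A_Z\otimes E\otimes B_{\bar ZX}$ to be
\begin{equation}\label{eq:v}
\sum_tA_{t^*}\otimes1_E\otimes B_{t'},
\end{equation}
where $t$ runs over an orthonormal basis. The sum does not depend on the basis and is natural in $X$. The isometries $t$ decompose the objects $XY$, and the isometries $t'$ decompose the objects $\bar ZX$. Hence $v_X$ is unitary. Compatibility with products follows from the identity $((1\otimes t_2)t_1)'=(t_1'\otimes1)t_2'$.

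Additivity and fullness are clear. The isomorphism in (1) is given by the unitaries $B_{\bar Y}\otimes W_i\to W_o\otimes M_{\bar Y}$. It respects \eqref{eq:v} because these unitaries are natural and compatible with products. Statement (2) follows from $r(Y)r(\bar Y)=d(Y)^2$.
\end{proof}

To obtain outerness we use twisted traces. For $X\in\cC_{ii}$, a \emph{twisted trace} on $B_X$ is a bounded functional $f$ with $f(b\xi)=f(\xi b)$ for $b\in B_i$ and $\xi\in B_X$. Like an ordinary trace, it extends to each finitely generated projective Hilbert $B_i$-module $L$. The extension is the functional $f_L$ on $\Hom(L,L\otimes B_X)$ whose value on the rank one operator $\theta_{\eta\otimes\xi,\eta'}$ is $f(\langle\eta',\eta\rangle\xi)$. We have
\begin{equation}\label{eq:cyclic}
f_L((u\otimes1)T)=f_{L'}(Tu)\qquad(u\colon L'\to L,\ T\colon L\to L'\otimes B_X).
\end{equation}
If $L$ is full, every twisted trace $F$ on $\Hom(L,L\otimes B_X)$ has the form $f_L$. Indeed, choose $\eta_a\in L$ with $\sum_a\langle\eta_a,\eta_a\rangle=1$ and put $f(\xi)=\sum_aF(\theta_{\eta_a\otimes\xi,\eta_a})$.

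\begin{lem}\label{lem:collapse}
Let $\bA$ and $\bB$ be models. Let $D$ be a simple unital C*-algebra with a unique tracial state, let $\sigma\colon A_o\to D$ be a unital embedding, and let $\pi\colon D\to M_N(B_o)$ be a unital $*$-homomorphism. Let $E=B_o^N$ with the left action $\pi\circ\sigma$, and let $\ph\colon\bA\to\bB^{\widehat E}$ be the associated morphism.
\begin{enumerate}
\item For each nonzero $a\in A_i$, the element $\ph(a)$ is full.
\item There is a tracial state $\tau_{\sigma}$ on $A_i$, independent of $\bB$ and $\pi$, such that $\tau\circ\ph=\tau_\sigma$ for every tracial state $\tau$ on $\End(\widehat E_i)$.
\item If $X\in\Irr\cC_{ii}\setminus\{\one_i\}$, then every twisted trace on $B^{\widehat E}_X$ vanishes on $\ph(A_X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $Y\in\Irr\cC_{io}$ put $D_Y=\End_D(A_Y\otimes_\sigma D)$. This algebra is simple with a unique tracial state $\tau_Y$, and $A_i$ embeds unitally in it. On $A_i$, the map $\ph$ factors unitally through $\bigoplus_YD_Y$. This proves (1). By Lemma~\ref{lem:average}(2) it also proves (2), with $\tau_\sigma=\Delta^{-1}\sum_Yd(Y)^2\tau_Y$.

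(3): Let $f$ be a twisted trace on $B_X$. For $V\in\cC_{oi}$ and $s\colon V\to VX$, put $\lambda_V(s)=f_{B_V}(B_s)$. For a finitely generated projective Hilbert $B_o$-module $L$, the functional
\begin{equation}\label{eq:trace}
T\mapsto f_{L\otimes B_V}(T\otimes B_s)
\end{equation}
is a bounded trace on $\End(L)$, by \eqref{eq:cyclic}. Its value at $1$ is additive in $L$. So this value is $n\lambda_V(s)$ when $L$ has integer rank $n$. In particular, $\lambda_{ZV}(1_Z\otimes s)=d(Z)\lambda_V(s)$ for $Z\in\cC_{oo}$.

We claim that $\lambda_V(s)=0$. Fix $W\in\Irr\cC_{oi}$. Let $Z$ run over $\Irr\cC_{oo}$, and let $u$ run over an orthonormal basis of $\Hom(Z,W\bar V)$. The morphisms
\[
w_u=(d(W)/d(Z))^{1/2}(u^*\otimes1_V)(1_W\otimes\gamma_V)
\]
form an orthonormal basis of $\Hom(W,ZV)$. Since $\sum_{Z,u}uu^*=1$,
\[
\sum_{Z,u}d(Z)(w_u^*\otimes1_X)(1_Z\otimes s)w_u
=d(W)\,1_W\otimes\big((\gamma_V^*\otimes1_X)(1_{\bar V}\otimes s)\gamma_V\big).
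\]
The right side is zero because $\Hom(\one_i,X)=0$. Apply $\lambda_W$ and sum over $W$. By \eqref{eq:cyclic} we get
\[
0=\sum_Zd(Z)\lambda_{ZV}(1_Z\otimes s)=\Delta\lambda_V(s),
\]
which proves the claim.

Now let $\xi\in A_X$. Only the diagonal blocks of $\ph(\xi)$ contribute to $f_{\widehat E_i}(\ph(\xi))$. By \eqref{eq:v}, the block indexed by $Y$ is a sum of operators $T\otimes B_s$, where $s\colon\bar Y\to\bar YX$ and $T$ lies in $D_Y\subset\End(A_Y\otimes E)$. The bounded trace \eqref{eq:trace} restricts to a multiple of $\tau_Y$ on $D_Y$, and it vanishes at $1$ by the claim. Hence it vanishes on $D_Y$.
\end{proof}

\section{Actions on UHF algebras}

Recall the construction of inductive limit actions \cite{CHJ}. Let $\cM=\bigoplus_i\cM_i$ be an indecomposable, finitely semisimple, unitary right module category over $\cC$. Let $m=(m_i)$, where $m_i\in\cM_i$ contains every simple object of $\cM_i$. Then
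\[
F(m)_X=\Hom(m_j,m_iX),\qquad \xi\eta=(\xi\otimes1)\circ\eta,\qquad\langle\xi,\eta\rangle=\xi^*\circ\eta
\]
defines an action $\bF(m)$ on the finite dimensional algebras $\End(m_i)$. Their $K_0$-groups are the groups $K_0(\cM_i)$, and $[F(m)_X]=[m_iX]$.

A nonzero unitary module functor $\Phi\colon\cM\to\cM$ gives an injective morphism $\bF(m)\to\bF(\Phi m)$. We put
\[
\bF(\Phi,m)=\varinjlim_n\bF(\Phi^nm).
\]

\begin{prp}\label{prp:rankone}
Suppose that $[m_iX]=r(X)[m_j]$ for all $X\in\cC_{ij}$. Suppose also that, for some $k\geq1$ and all $i$,
\[
\Phi K_0(\cM_i)\subset\Z[m_i],\qquad[\Phi m_i]=k[m_i].
\]
Then $(\cC,r)$ acts on $\cD_R$ whenever $1/k\in R$.
\end{prp}

\begin{proof}
The algebras of $\bF(\Phi,m)$ are unital AF algebras with $(K_0,[1])\cong(\Z[1/k],1)$. So they are isomorphic to $M_{k^\infty}$, which means $\C$ if $k=1$. The ranks are given by $r$. Now tensor with $\cD_R$.
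\end{proof}

The next statement is well known for fusion categories; compare \cite{EG,CHJ}.

\begin{cor}\label{cor:generic}
If $1/\Delta\in R$, then $(\cC,r)$ acts on $\cD_R$.
\end{cor}

\begin{proof}
Take $\cM_i=\cC_{oi}$ and $[m_i]=\sum_{Y\in\Irr\cC_{oi}}r(\bar Y)[Y]$. By Frobenius reciprocity, the multiplicity of a simple object $Z$ in $m_iX$ is $r(X\bar Z)$. Hence $[m_iX]=r(X)[m_j]$. Let $\Phi$ be left multiplication by $m_o$. Then $[\Phi Y]=r(Y)[m_i]$ for $Y\in\cC_{oi}$, and $[\Phi m_i]=\Delta[m_i]$.
\end{proof}

Now let $\cC$ be an integral fusion category. Put $L=K_0(\cM)$, and let $\Lambda$ be the Grothendieck ring of the module endofunctors of $\cM$. By the Perron--Frobenius theorem there is a unique primitive vector $m\in L$ with positive coordinates such that $mX=d(X)m$ for all $X$. The action of $\Lambda$ commutes with that of $\cC$, so $xm=d(x)m$ for $x\in\Lambda$. Here $d\colon\Lambda\to\Z$ is the dimension. By the \emph{trivial module} we mean $\F_p$ with $\Lambda$ acting through $d$.

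\begin{prp}\label{prp:criterion}
Each of the following conditions implies that $\cC$ acts on $\cD_{(p)}$.
\begin{enumerate}
\item There is $x\in\Lambda$ with $xL\subset\Z m$ and $p\nmid d(x)$.
\item The trivial module occurs exactly once among the composition factors of the $\Lambda$-module $L/pL$.
\end{enumerate}
\end{prp}

\begin{proof}
(1): Let $\nu=\sum_yd(y)y$, where $y$ runs over the simple module endofunctors. Then $y\nu=d(y)\nu$. Since $\cM$ is indecomposable over its dual category, the Perron--Frobenius theorem gives $\nu L\subset\Z m$. For large $c$, the element $x+pc\nu$ is the class of a nonzero module functor. Its dimension is prime to $p$, so Proposition~\ref{prp:rankone} applies.

(2): Let $\Z_p$ be the ring of $p$-adic integers. Choose a primitive idempotent $e\in\Lambda\otimes\Z_p$ with $d(e)=1$. It generates the projective cover of the trivial module, so $e(L\otimes\Z_p)$ has rank one. This module contains the primitive vector $m$, and hence equals $\Z_pm$.

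Let $J$ be the kernel of the map $\Lambda\to\Hom(L,L/\Z m)$. Since $\Z_p$ is flat over $\Z$, we have $e\in J\otimes\Z_p$. Therefore $d(J)\not\subset p\Z$, which is condition (1).
\end{proof}

\section{The local--global principle}

We use the following known results.

\begin{thm}\label{thm:known}
Let $R\subset\Q$ be a unital subring. Let $A$ be a separable, unital, nuclear C*-algebra which satisfies the UCT, with $(K_0(A),[1],K_1(A))\cong(R,1,0)$.
\begin{enumerate}
\item If $A$ has a faithful tracial state, then $A$ embeds unitally in $\cD_R$.
\item If $A$ is simple and has a unique tracial state, then $A\otimes\cZ\cong\cD_R$.
\item The two factor embeddings $\cD_R\to\cD_R\otimes\cD_R$ are homotopic through unital $*$-homomorphisms.
\end{enumerate}
\end{thm}

Part (1) is a special case of the existence theorem for embeddings \cite[Theorem~B and Corollary~C]{CGSTW}. Part (2) is a special case of the classification theorem, the work of many authors; see \cite[Theorem~A]{CGSTW}. In both cases compatibility of traces with $K_0$ is automatic, because $(R,1)$ has only one state. Part (3) follows from \cite[Theorem~2.2]{DW}.

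By Corollary~\ref{cor:generic} we can fix a $\Q$-model $\bU$ with $U_i\cong\cU_\infty$ for all $i$. Note that a module of integer rank over $\cU_\infty$, or over $C([0,1],\cU_\infty)$, is free.

\begin{lem}\label{lem:glue}
If $(\cC,r)$ has an $R_0$-model and an $R_1$-model, and $R_0+R_1=\Q$, then it has an $(R_0\cap R_1)$-model.
\end{lem}

\begin{proof}
Let $\bB^s$ be an $R_s$-model. Theorem~\ref{thm:known}(1) gives a unital $*$-homomorphism $B^s_o\to U_o$. Average the resulting correspondence. The modules of the average have rank $\Delta$, so they are free. Thus we have morphisms $\bB^s\to\bU\otimes M_\Delta(\C)$ for $s=0,1$. Apply Lemma~\ref{lem:cylinder}.
\end{proof}

The next lemma is the main step. It lets us pass to simple algebras without inverting any prime.

\begin{lem}\label{lem:step}
Let $\bA$ be an $R$-model and let $n\geq1$. There are an $R$-model $\bA'$ and a morphism $\psi\colon\bA\to\bA'$ with the following properties, for each $i$.
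\begin{enumerate}
\item $\psi(a)$ is full in $A_i'$ for every nonzero $a\in A_i$.
\item $\|\tau\circ\psi-\tau'\circ\psi\|\leq4/n$ for all tracial states $\tau,\tau'$ on $A'_i$.
\item Let $X\in\Irr\cC_{ii}\setminus\{\one_i\}$. Let $f$ be a twisted trace on $A'_X$, and let $\tau$ be a tracial state on $A_i'$ with $|f(\eta)|^2\leq\tau(\langle\eta,\eta\rangle)$ for all $\eta$. Then $\|f\circ\psi\|\leq2/\sqrt n$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D=\cD_R$ and choose a unital embedding $\sigma\colon A_o\to D$. For a model $\bB$, let $S(\bB)$ be the average of $B_o\otimes D$ with the left action $1\otimes\sigma$. This is an equivariant correspondence of rank $\Delta$ from $\bA$ to $\bB\otimes D$. We construct $\bA'$ as a cylinder.

\smallskip
\emph{The end points.} For $s=0,1$ put $k_s=1+(n+s)\Delta$. These two integers are coprime. Put
\[
R_0=R[1/k_0],\qquad R_1=R[1/\ell:\ell\text{ prime},\ \ell\nmid k_0].
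\]
Then $k_s$ is invertible in $R_s$, and we have $R_0\cap R_1=R$ and $R_0+R_1=\Q$.

Let $J$ be the equivariant correspondence from $\bA$ to $\bA\otimes D$ with $J_i=A_i\otimes D$ and the left action $a\mapsto a\otimes1$. Put
\[
E^s=J\oplus S(\bA)^{\oplus(n+s)},\qquad\bB^s=(\bA\otimes D)^{E^s}\otimes\cD_{R_s}.
\]
Every $E^s_i$ has rank $k_s$, so $\bB^s$ is an $R_s$-model. Let $\theta^s\colon\bA\to\bB^s$ be the morphism associated with $E^s$, tensored with the unit of $\cD_{R_s}$.

\smallskip
\emph{The interior.} Put $\bU'=\bU\otimes D\otimes D$ and $W=S(\bU)\otimes D$. Then $W$ is an equivariant correspondence from $\bA\otimes D$ to $\bU'$.

The composite $J\otimes W$ is the average of $U'_o$ with the left action $1\otimes\sigma\otimes1$. The right module $S(\bU)_o$ is free of rank $\Delta$. So, by Lemma~\ref{lem:average}(1), the composite $S(\bA)\otimes W$ is the average of $\Delta$ copies of $U_o'$ with the left action $1\otimes1\otimes\sigma$.

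Put $N=k_0k_1$. It follows that $E^s\otimes W^{\oplus k_{1-s}}$ is the average of $(U_o')^N$ with a left action $\pi_s\circ\sigma$, where $\pi_s\colon D\to M_N(U'_o)$ is diagonal and each diagonal entry is one of the two factor embeddings of $D$. By Theorem~\ref{thm:known}(3) there is a unital $*$-homomorphism
\[
\pi\colon D\to M_N(C([0,1],U_o'))
\]
which equals $\pi_0$ on $[0,1/3]$ and $\pi_1$ on $[2/3,1]$. Let $V$ be the average of the correspondence given by $\pi\circ\sigma$. It goes from $\bA$ to $\bU'\otimes C([0,1])$, and its fiber at $s=0,1$ is $E^s\otimes W^{\oplus k_{1-s}}$.

Each $V_i$ is free of rank $\Delta N$. Choose an orthonormal basis which is constant on $[0,1/3]$ and on $[2/3,1]$, and put
\[
\bM=\bU'\otimes M_{\Delta N}(\C)\otimes\cD_{R_0}\otimes\cD_{R_1}.
\]
This is a $\Q$-model. The morphism associated with $V$ gives a continuous path of morphisms $\psi_t\colon\bA\to\bM$, constant on those two intervals. Tensoring with $W^{\oplus k_{1-s}}$, and sending $\cD_{R_s}$ to its own tensor factor, gives morphisms $\ph^s\colon\bB^s\to\bM$ with $\ph^s\circ\theta^s=\psi_s$.

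Let $\bA'$ be the cylinder of $\ph^0$ and $\ph^1$. It is an $R$-model by Lemma~\ref{lem:cylinder}. Define
\[
\psi(\xi)=\big(\theta^0(\xi),\ (\psi_t(\xi))_{t\in[0,1]},\ \theta^1(\xi)\big).
\]

\smallskip
\emph{Proof of (1) and (2).} Let $q_s\in B^s_i$ be the projection onto $J_i$. Every tracial state of $B^s_i$ has the value $1/k_s$ at $q_s$. The projection $1-q_s$ is full, since $S(\bA)_i$ is a full module.

By Lemma~\ref{lem:collapse}(1), the image of a nonzero $a\in A_i$ is full in every fiber of $A'_i$. Every irreducible representation of $A_i'$ factors through a fiber, so (1) holds.

By Lemma~\ref{lem:collapse}(2), a tracial state on an interior fiber pulls back to $\tau_\sigma$. A tracial state on $B^s_i$ pulls back to a state within $2/k_s$ of $\tau_\sigma$. Every extreme tracial state of $A'_i$ factors through a fiber, so (2) holds.

\smallskip
\emph{Proof of (3).} Choose nonnegative continuous functions with $g_0+g+g_1=1$, supported in $[0,1/3)$, $(0,1)$ and $(2/3,1]$ respectively. Define
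\[
f_0(b)=f(b,g_0\ph^0(b),0),\qquad F(\eta)=f(0,g\eta,0),\qquad f_1(b)=f(0,g_1\ph^1(b),b).
\]
Using the square roots of the three functions, one sees that these are twisted traces on $B^0_X$, $C([0,1],M_X)$ and $B^1_X$. Since the path is constant near its ends,
\[
f(\psi(\xi))=f_0(\theta^0(\xi))+F\big((\psi_t(\xi))_t\big)+f_1(\theta^1(\xi)).
\]
The middle term vanishes by Lemma~\ref{lem:collapse}(3), applied to $V$. The same statement, applied to each summand $S(\bA)$ of $E^s$, gives $f_s(\theta^s(\xi))=f_s(\theta^s(\xi)q_s)$.

The functional $b\mapsto\tau(b,g_0^2\ph^0(b),0)$ is a positive trace on $B^0_i$ of norm at most one. Its value at $q_0$ is therefore at most $1/k_0$. The hypothesis on $f$ now gives
\[
|f_0(\theta^0(\xi)q_0)|^2\leq\|\xi\|^2/k_0\leq\|\xi\|^2/n.
\]
The same estimate holds at the other end, and (3) follows.
\end{proof}

\begin{thm}\label{thm:main}
Let $\cC$ be a unitary multifusion category with all $\cC_{ij}\neq0$, and let $r$ be a rank function. For a unital subring $R\subset\Q$, the following are equivalent.
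\begin{enumerate}
\item $(\cC,r)$ acts outerly on $\cD_R$.
\item $(\cC,r)$ has an $R$-model.
\item $(\cC,r)$ acts on $\cD_{(p)}$ for every prime $p$ which is not invertible in $R$.
\end{enumerate}
In (3) it suffices to consider the primes dividing $\Delta$.
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is trivial. The last sentence follows from Corollary~\ref{cor:generic}.

$(2)\Rightarrow(1)$: Let $\bA^1$ be an $R$-model. Obtain $\bA^{n+1}$ from $\bA^n$ by Lemma~\ref{lem:step} with parameter $n$, and let $\bA$ be the inductive limit. The connecting maps are injective, and they induce the identity on $R$. Each $A_i$ is separable and nuclear, satisfies the UCT, and has $K$-theory $(R,1,0)$. The ranks are given by $r$.

By Lemma~\ref{lem:step}(1), the algebra $A_i$ is simple. It has a tracial state $\tau$ by compactness, and $\tau$ is unique by Lemma~\ref{lem:step}(2).

Let $X\in\Irr\cC_{ii}\setminus\{\one_i\}$, and let $\zeta\in A_X$ be a central vector of norm at most one. Then $f(\eta)=\tau(\langle\zeta,\eta\rangle)$ is a twisted trace with $|f(\eta)|^2\leq\tau(\langle\eta,\eta\rangle)$. By Lemma~\ref{lem:step}(3), its restriction to $A^n_X$ has norm at most $2/\sqrt n$. These subspaces increase and have dense union, so $f=0$. Since $\tau$ is faithful, $\zeta=0$.

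Thus $\bA$ is outer, and so is $\bA\otimes\cZ$. Theorem~\ref{thm:known}(2) gives $A_i\otimes\cZ\cong\cD_R$.

$(1)\Rightarrow(3)$: Tensor with $\cD_{(p)}$.

$(3)\Rightarrow(2)$: Let $p_1,\dots,p_l$ be the prime divisors of $\Delta$ which are not invertible in $R$. Put $R_0=R[1/\Delta]$ and $R_j=R_{j-1}\cap\Z_{(p_j)}$, so that $R_l=R$. There is an $R_0$-model by Corollary~\ref{cor:generic}. Since $p_j$ is invertible in $R_{j-1}$, we have $R_{j-1}+\Z_{(p_j)}=\Q$. So Lemma~\ref{lem:glue} gives an $R_j$-model for each $j$, by induction.
\end{proof}

\begin{cor}\label{cor:fusion}
Let $\cC$ be an integral unitary fusion category. There is a set $\Sigma(\cC)$ of prime divisors of $\dim\cC$ such that $\cC$ acts on $\cD_R$ if and only if every prime in $\Sigma(\cC)$ is invertible in $R$. The action can then be chosen to be outer.
\end{cor}

\begin{proof}
Let $\Sigma(\cC)$ be the set of primes $p$ such that $\cC$ does not act on $\cD_{(p)}$.
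\end{proof}

\section{Fusion categories acting on the Jiang--Su algebra}

Let $G$ be a finite group. We first show that the obstruction found by Evington and Gir\'on Pacheco for pointed categories is the only one.

\begin{prp}\label{prp:pointed}
Let $\omega\in H^3(G,\mathbb T)$ have order $k$. Then $\Hilb_G^\omega$ acts on $\cD_R$ if and only if $1/k\in R$.
\end{prp}

\begin{proof}
By Corollary~\ref{cor:fusion} we may take $R=\Z_{(p)}$. An invertible correspondence of rank one over $\cD_{(p)}$ comes from an automorphism. So an action is an $\omega$-anomalous action of $G$. By \cite[Theorem~B]{EG}, such an action on a UHF algebra forces $k^\infty$ to divide its supernatural number. Hence $p\nmid k$.

Conversely, suppose that $p\nmid k$, and let $H$ be a Sylow $p$-subgroup. Represent $\omega$ by a cocycle with values in the group $\mu_k$ of $k$-th roots of unity. Its restriction to $H$ is the coboundary of a $\mu_k$-valued cochain. This cochain defines a Q-system supported on $H$. The left modules over the Q-system form a module category with $K_0$-group $\Z[H\backslash G]$.

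By \cite{Os}, the bimodules supported on $HgH$ correspond to projective representations of $H\cap gHg^{-1}$, for a $2$-cocycle built from $\omega$ and the cochain. That cocycle takes values in $\mu_k$, so it is a coboundary. Hence there is a bimodule which is one dimensional in every degree $g\in G$. It sends each coset to the sum of all cosets, and its dimension is $[G:H]$. Apply Proposition~\ref{prp:criterion}(1).
\end{proof}

For subgroups $H,K\subset G$, let ${}_K\cG_H$ be the category of finite dimensional $G$-graded Hilbert spaces with commuting unitary actions of $K$ on the left and $H$ on the right, compatible with the grading. These categories are multiplied by taking tensor products over the middle subgroup. Put
\[
\cC(G,H)={}_H\cG_H.
\]
This is an integral fusion category of dimension $|G|$, with $d(X)=\dim_\C(X)/|H|$.

We recall two facts from \cite{Os}. First, ${}_K\cG_H$ is an indecomposable module category over $\cC(G,H)$, and its module endofunctors are given by ${}_K\cG_K$. Second, $\cC(G,H)$ has a fiber functor if and only if there are a subgroup $K$ with $G=KH$ and a $2$-cocycle on $K$ whose restriction to $K\cap H$ is nondegenerate.

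Let $P_G$ be the projective cover of the trivial $\F_pG$-module. Its dimension is a multiple of the order of a Sylow $p$-subgroup. The case of equality was studied by Malle and Weigel \cite{MW}. We show that it governs actions on $\cZ$. The following lemma supplies the obstruction. We write $k_*(B)=K_*(B\otimes\cO_{p+1})$ for $K$-theory with coefficients in $\F_p$.

\begin{lem}\label{lem:cyclic}
Let $H$ be a nontrivial cyclic $p$-group acting on a separable C*-algebra $B$. Suppose that $k_0(B\rtimes H)\cong\F_p$ and $k_1(B\rtimes H)=0$, and that $K_0(B)$ is not $p$-divisible. Then $k_0(B)\cong\F_pH$ as an $H$-module.
\end{lem}

\begin{proof}
Put $A=B\rtimes H$ and $V=k_0(B)$. Then $V\neq0$, because $V$ contains $K_0(B)/p$. Let $h$ generate $H$, and let $\beta$ be the corresponding generator of the dual action. The operator $1-h$ is nilpotent on $k_*(B)$, with $(1-h)^{|H|}=0$. The automorphism $\beta$ acts trivially on $k_0(A)=\F_p$.

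The inclusions $B\subset A\subset A\rtimes\widehat H\cong M_{|H|}(B)$ give maps
\[
\ind\colon V\to k_0(A),\qquad\res\colon k_0(A)\to V,\qquad\res\circ\ind=\sum_{g\in H}g.
\]
By the Pimsner--Voiculescu sequence, $k_0(A)\to k_0(A\rtimes_\beta\Z)$ is an isomorphism and $k_1(A\rtimes_\beta\Z)\cong\F_p$. On the other hand, $A\rtimes_\beta\Z$ is the mapping torus of the dual automorphism of $A\rtimes\widehat H$, and evaluation at a point is the natural quotient map \cite[10.3.2 and 10.7.1]{Bl}. We obtain an exact sequence
\[
k_0(A)\xrightarrow{\res}V\xrightarrow{1-h}V\to\F_p\to k_1(B)\xrightarrow{1-h}k_1(B).
\]
A nilpotent operator on a nonzero vector space has nonzero kernel and nonzero cokernel. Hence $\res$ is injective, and $V$ is a single Jordan block of size at most $|H|$. Also, $V\to\F_p$ is onto. So $1-h$ is injective on $k_1(B)$, and $k_1(B)=0$.

The Pimsner--Voiculescu sequence now shows that $V\to k_0(B\rtimes_h\Z)$ is onto. Since $B\rtimes_h\Z$ is the mapping torus of $\beta$, the map $k_0(B\rtimes_h\Z)\to k_0(A)$ is onto as well. Thus $\ind$ is onto. It follows that $(1-h)^{|H|-1}=\sum_{g\in H}g$ is nonzero on $V$, and the Jordan block has size $|H|$.
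\end{proof}

\begin{thm}\label{thm:sylow}
Let $H$ be a Sylow $p$-subgroup of a finite group $G$.
\begin{enumerate}
\item If $\dim P_G=|H|$, then $\cC(G,H)$ acts outerly on $\cZ$.
\item If $H$ is cyclic and $\dim P_G>|H|$, then $\cC(G,H)$ acts on $\cD_R$ if and only if $1/p\in R$.
\item If $H$ is cyclic, then $\cC(G,H)$ has a fiber functor if and only if $G$ has a subgroup of index $|H|$.
\end{enumerate}
\end{thm}

\begin{proof}
First let $\ell\neq p$ be a prime. Take the module category ${}_G\cG_H\simeq\Rep(H)$, on which ${}_G\cG_G\simeq\Rep(G)$ acts by restriction and tensor product. The vector $m$ is the regular representation of $H$. Let $K$ be a Sylow $\ell$-subgroup of $G$. The representation $\C[G/K]$ has dimension prime to $\ell$, and its restriction to $H$ is free. By Proposition~\ref{prp:criterion}(1), $\cC(G,H)$ acts on $\cD_{(\ell)}$. By Corollary~\ref{cor:fusion}, only the prime $p$ remains to be considered in (1) and (2).

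(1): Take the module category ${}_{\{1\}}\cG_H$. Here $\Lambda=\Z G$ and $L=\Z[G/H]$. Since $P_G$ is free over $\F_pH$, the multiplicity of the trivial module in $L/pL$ is
\[
\dim\Hom_G(P_G,\F_p[G/H])=\dim\Hom_H(P_G,\F_p)=\frac{\dim P_G}{|H|}=1.
\]
Apply Proposition~\ref{prp:criterion}(2).

(2): The hypothesis implies $H\neq\{1\}$. Suppose that $\cC(G,H)$ acts on $\cD_{(p)}$. This category consists of the bimodules over the Q-system $\C H$ in $\Hilb_G$, and actions pass between Morita equivalent categories \cite{CHJP,AKK}. So, after stabilization, our action is the canonical one on $B\rtimes H$, for some action of $G$ on a separable C*-algebra $B$. The bimodule $B\rtimes G$ over $B\rtimes H$ corresponds to the object $\ell^2(G)$, of dimension $[G:H]$. It therefore acts on $K_0(B\rtimes H)\cong\Z_{(p)}$ as multiplication by $[G:H]$.

The composite $K_0(B\rtimes H)\to K_0(B)\to K_0(B\rtimes H)$ of restriction and induction is the sum of the dual automorphisms. These have finite order and preserve positivity, so the composite is multiplication by $|H|$. Hence $K_0(B)$ has a nonzero homomorphism to $\Z_{(p)}$ and is not $p$-divisible. By Lemma~\ref{lem:cyclic}, the $G$-module $V=k_0(B)$ is isomorphic to $\F_pH$ as an $H$-module.

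Induce from $B$ to $B\rtimes G$ and restrict back, passing through $B\rtimes H$ both times. This gives
\[
\sum_{g\in G}g=[G:H]\,\res\circ\ind=[G:H]\sum_{g\in H}g\neq0\qquad\text{on }V.
\]
Write $P_G=\F_pGe$ with $e$ a primitive idempotent. The socle of $P_G$ is spanned by $\nu=\sum_{g\in G}g$. Choose $v\in V$ with $\nu v\neq0$. The map $x\mapsto xv$ from $P_G$ to $V$ is nonzero on the socle, and so it is injective. Hence $\dim P_G\leq|H|$, a contradiction.

(3): A nontrivial cyclic group has no nondegenerate $2$-cocycle. So a fiber functor exists exactly when $G=KH$ for a subgroup $K$ with $K\cap H=\{1\}$. Since $H$ is a Sylow subgroup, this is equivalent to $[G:K]=|H|$.
\end{proof}

\begin{cor}\label{cor:exotic}
Let $p\geq13$ be a prime, and let $H\subset G=\PSL_2(\F_p)$ be a subgroup of order $p$. Then $\cC(G,H)$ has no fiber functor. It acts outerly on $\cZ$, and hence on every simple unital $\cZ$-stable C*-algebra.
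\end{cor}

\begin{proof}
The module $P_G$ has dimension $p$ \cite[Section~7]{Al}. By a theorem of Galois, $G$ has no subgroup of index $p$ when $p>11$ \cite[II.8.28]{Hu}.
\end{proof}

\begin{exa}
Let $G=A_5$ and $|H|=3$. The order of $\mathrm{GL}_3(\F_3)$ is not divisible by $5$, so every three dimensional $\F_3G$-module is trivial. Hence $\dim P_G>3$, and $\cC(G,H)$ does not act on $\cZ$. Its invertible objects generate $\cC(N_G(H),H)=\cC(S_3,H)$, which has a fiber functor. So this obstruction does not come from a pointed subcategory.
\end{exa}

\section{Finite depth inclusions of strongly self-absorbing algebras}

Recall the relation between inclusions and actions \cite{Iz,KPW}. Let $P\subset A$ be an irreducible inclusion of simple unital C*-algebras with finite Watatani index. The correspondence $\iota={}_PA_A$ and its conjugate generate a category $\cC$ with $I=\{1,2\}$, which acts outerly on $A_1=P$ and $A_2=A$. The pair $(\cC,\iota)$ is the \emph{standard invariant}, and the index equals $d(\iota)^2$. The inclusion has \emph{finite depth} if $\cC$ has finitely many simple objects.

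Conversely, an outer action of $\cC$ on simple algebras, with $A_\iota\cong A_2$ as a right module, gives an inclusion $A_1\subset A_2$ with standard invariant $(\cC,\iota)$. Since $\cD_R$ has cancellation, for $A_2\cong\cD_R$ the last condition says that $A_\iota$ has rank one.

\begin{cor}\label{cor:inclusion}
An irreducible standard invariant $(\cC,\iota)$ of finite depth comes from an inclusion $\cZ\subset\cZ$ if and only if it comes from an inclusion $\cD_{(p)}\subset\cD_{(p)}$ for every prime $p$.
\end{cor}

\begin{proof}
For necessity, tensor with $\cD_{(p)}$.

Conversely, in any inclusion $\cD_{(p)}\subset\cD_{(p)}$ with this standard invariant, the rank of $X$ is $d(X)$ on $\cC_{11}$ and $\cC_{22}$. Since $\iota$ has rank one, the rank is $d(X)/d(\iota)$ on $\cC_{12}$ and $d(X)d(\iota)$ on $\cC_{21}$. These numbers do not depend on $p$, and they lie in every $\Z_{(p)}$. So they are integers and define a rank function. Apply Theorem~\ref{thm:main}.
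\end{proof}

Let $n\geq3$, and put $G=H_1=S_n$ and $H_2=S_{n-1}$. Define
\[
\cC_{ij}={}_{H_i}\cG_{H_j},\qquad r(X)=\dim_\C(X)/|H_i|\quad(X\in\cC_{ij}).
\]
The object $\iota=\ell^2(G)\in\cC_{12}$ is simple, with $r(\iota)=1$ and $r(\bar\iota)=n$. Thus $d(\iota)^2=n$. The pair $(\cC,\iota)$ is the standard invariant of the fixed point inclusion $B^{S_n}\subset B^{S_{n-1}}$ for an outer action of $S_n$. At the primes dividing $n$, our local model will be a cylinder of AF algebras.

\begin{prp}\label{prp:symmetric}
For every prime $p$, this pair $(\cC,r)$ has a $\Z_{(p)}$-model.
\end{prp}

\begin{proof}
Let $\cM_i={}_{\{1\}}\cG_{H_i}$, and put
\[
L_i=K_0(\cM_i)\otimes\Z_{(p)}=\Z_{(p)}[G/H_i].
\]
Thus $L_1$ is the trivial module and $L_2$ is the permutation module $\Z_{(p)}^n$. Let $m_i=\ell^2(G)\in\cM_i$. Its class, also written $m_i$, is the sum of all cosets. We have $m_iX=r(X)m_j$ in $L_j$.

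\smallskip
\emph{Step 1.} We find orthogonal idempotents $e,e'\in\Z_{(p)}G$, of augmentation $1$ and $0$, and an element $a\in e'(\Z_{(p)}G)e$, such that
\begin{equation}\label{eq:exact}
0\to\Z_{(p)}m_i\to eL_i\xrightarrow{\ a\ }e'L_i\to0
\end{equation}
is exact for $i=1,2$.

Write $1$ as a sum of orthogonal primitive idempotents in $\Z_pG$. Since $\Q G$ is a product of matrix algebras over $\Q$, this system is conjugate to a system in $\Q G$ by a unit of $\Q_pG$. Approximate that unit by a unit of $\Q G$. We obtain a system of orthogonal idempotents in $\Q G\cap\Z_pG=\Z_{(p)}G$ which agrees with the original one modulo $p$. Let $e$ be its member of augmentation $1$.

Over any field, a nonconstant vector in the permutation module generates a submodule which contains all vectors with coordinate sum zero. To see this, subtract from the vector its image under a suitable transposition. So the only proper nonzero submodules are the constants and the vectors with sum zero.

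If $p\nmid n$, the trivial module therefore occurs once in $L_2/pL_2$. In this case take $e'=a=0$.

If $p\mid n$, then $L_2/pL_2$ is uniserial with composition factors $\F_p,T,\F_p$, where $T$ is absolutely simple of dimension $n-2$. The module $T$ is nontrivial; for $n=p=3$ it is the sign module. Let $e'$ be a member of our system which corresponds to $T$. Then $eL_2$ has rank two and $e'L_2$ has rank one.

The subspace $e(L_2/pL_2)$ contains a vector with nonzero coordinate sum, and that vector generates $L_2/pL_2$. So there is $g\in G$ such that $a=e'ge$ is nonzero on $L_2/pL_2$. Then $a\colon eL_2\to e'L_2$ is onto. Its kernel has rank one and contains the primitive vector $m_2$. This proves \eqref{eq:exact} for $i=2$. The case $i=1$ is immediate.

\smallskip
\emph{Step 2.} Put $\nu=\sum_{g\in G}g$. Choose a positive integer $c$ prime to $p$ with $ce,ce',ca\in\Z G$. For a large multiple $b$ of $p$, the elements
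\[
x=ce+b\nu,\qquad x'=x+ce',\qquad y_0=x,\qquad y_1=x+ca
\]
have positive integer coefficients. They all have augmentation $k=c+b|G|$. Since $e'\nu=a\nu=\nu a=0$,
\[
y_0x=x^2=x'y_0,\qquad y_1x=x^2+c^2a=x'y_1.
\]

An element $z\in\Z G$ with positive coefficients is the class of a $G$-graded Hilbert space, unique up to a unitary. Left multiplication by that space is a module endofunctor $\Phi_z$ of $\cM$. So there are unitary isomorphisms of module functors $\Phi_{y_s}\Phi_x\cong\Phi_{x'}\Phi_{y_s}$. Fix one for each $s$ and iterate it. This gives morphisms
\[
\bF(\Phi_x^lm)\to\bF(\Phi_{y_s}\Phi_x^lm)\cong\bF(\Phi_{x'}^l\Phi_{y_s}m),
\]
which commute with the connecting maps by naturality. Both $\Phi_{y_0}m$ and $\Phi_{y_1}m$ are isomorphic to $m^{\oplus k}$. Hence we obtain two morphisms
\[
\ph^0,\ph^1\colon\ \bB=\bF(\Phi_x,m)\otimes\cD_{(p)}\ \longrightarrow\ \bM=\bF(\Phi_{x'},m^{\oplus k})\otimes\cD_{(p)}.
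\]
Let $\bA$ be their cylinder. The algebras $B_i$ and $M_i$ are simple AF algebras, because $x$ and $x'$ act on $\Z[G/H_i]$ by strictly positive matrices. So $\bA$ satisfies Definition~\ref{def:model}(1).

\smallskip
\emph{Step 3.} The element $x$ vanishes on $(1-e)L_i$. On $eL_i$ it is congruent to $c$ modulo $p$, and hence invertible. Therefore $K_0(B_i)=eL_i$, with $[1]=m_i$. In the same way, $K_0(M_i)=eL_i\oplus e'L_i$. Under these identifications $\ph^s_*=y_s$. The middle map in \eqref{eq:MV} is thus
\[
eL_i\oplus eL_i\to eL_i\oplus e'L_i,\qquad(u,v)\mapsto\big(x(u-v),\,-cav\big).
\]
By \eqref{eq:exact} it is onto, with kernel $\Z_{(p)}(m_i,m_i)$. So
\[
(K_0(A_i),[1],K_1(A_i))\cong(\Z_{(p)},1,0).
\]
The map $K_0(A_j)\to K_0(B_j)$ given by evaluation at an end point is injective. It sends $[A_X]$ to $m_iX=r(X)m_j$. Hence $\bA$ is a $\Z_{(p)}$-model.
\end{proof}

\begin{thm}\label{thm:index}
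Let $R\subset\Q$ be a unital subring. The set of Watatani indices of irreducible finite depth inclusions $P\subset A$ with $P\cong A\cong\cD_R$ is
\[
\{1,2,3,4,\dots\}\quad\text{if }1/2\in R,\qquad\{1,3,4,5,\dots\}\quad\text{if }1/2\notin R.
\]
For each $n\geq3$ there is an inclusion $\cZ\subset\cZ$ whose standard invariant is that of the pair $S_{n-1}\subset S_n$.
\end{thm}

\begin{proof}
Let $n\geq3$. By Proposition~\ref{prp:symmetric} and Theorem~\ref{thm:main}, the pair $(\cC,r)$ above acts on every $\cD_{(p)}$. By Theorem~\ref{thm:main} again, it acts outerly on $\cZ$. Since $r(\iota)=1$, we obtain the stated inclusion. Tensoring with $\cD_R$ realizes the index $n$ for every $R$.

If $1/2\in R$, consider the outer symmetry $\bigotimes\mathrm{Ad}\,\mathrm{diag}(1,-1)$ of $M_{2^\infty}$. Its fixed point algebra is isomorphic to $M_{2^\infty}$. Tensoring this inclusion with $\cD_R$ realizes the index $2$.

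Conversely, let $P\subset A$ be an inclusion as in the statement. The fusion category $\cC_{11}$ acts on $\cD_R$, so it is integral. Hence the index $d(\iota\bar\iota)$ is an integer.

Suppose that the index is $2$. Then $\iota\bar\iota=\one_1\oplus X$ with $X$ invertible of order two, and $A=P\oplus A_X$ is a saturated $\Z/2\Z$-grading. For the grading automorphism, $A\rtimes\Z/2\Z$ is Morita equivalent to $P$. If $1/2\notin R$, then Lemma~\ref{lem:cyclic} with $p=2$ shows that $k_0(A)$ has dimension two. But $k_0(A)=R/2R$ has dimension one. Therefore $1/2\in R$.
\end{proof}

\begin{cor}
Let $A$ be a simple unital $\cZ$-stable C*-algebra, for example any strongly self-absorbing C*-algebra. For every integer $n\geq3$ there is an irreducible inclusion $P\subset A$ of finite depth and index $n$ with $P\cong A$.
\end{cor}

\begin{proof}
Tensor the inclusion $\cZ\subset\cZ$ of Theorem~\ref{thm:index} with $A$.
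\end{proof}

\begin{rmk}
No proper inclusion $\cZ\subset\cZ$ has the Rokhlin property considered in \cite{OT}. A projection in the sequence algebra of $\cZ$ is represented by a sequence of zeros and ones, so its conditional expectation cannot be the inverse of the index.
\end{rmk}

\end{document}
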